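\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[The singularity conjecture for $\SL_3(\Z)$]{Long cuspidal excursions and the singularity conjecture for $\SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Furstenberg measure of every finitely supported, Zariski dense random walk on $\SL_3(\Z)$ is singular with respect to Lebesgue measure on the flag variety, and that its Hausdorff dimension is less than $3$. This settles the singularity conjecture of Kaimanovich and Le Prince for this lattice. The result follows from a strict inequality between entropy and Lyapunov exponents, which we obtain by studying orbits that stay in the cusp for a long time.
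\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

We prove the singularity conjecture for the lattice $\Gamma=\SL_3(\Z)$ in $G=\SL_3(\R)$. Let $\F$ be the three-dimensional variety of full flags in $\R^3$, and let $m$ be its rotation invariant probability measure. Throughout, $\mu$ is a finitely supported probability measure on $\Gamma$ whose support generates a Zariski dense subgroup of $G$. We do not assume that $\mu$ is symmetric. There is a unique probability measure $\nu$ on $\F$ with $\mu*\nu=\nu$. It is called the Furstenberg measure, and it is the hitting distribution of the random walk.

\begin{thm}[Singularity of the Furstenberg measure]\label{A}
For every $\mu$ as above, $\nu$ gives full mass to a set of Hausdorff dimension less than $3$. In particular, $\nu$ and $m$ are mutually singular.
\end{thm}

Furstenberg \cite{Fu} constructed infinitely supported walks on lattices for which $\nu$ is absolutely continuous. Kaimanovich and Le Prince \cite{KL} conjectured that finite support forces singularity, and showed that each finitely generated Zariski dense group carries \emph{some} finitely supported walk with singular $\nu$. Without discreteness the conjecture fails \cite{BPS,Bo}. For non-uniform lattices in $\SL_2(\R)$ it is a theorem of Guivarc'h and Le Jan \cite{GL}; see also \cite{GMT}, and \cite{RT} for higher dimensional hyperbolic spaces. Cocompact Fuchsian groups were treated recently by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}, and cocompact Kleinian groups by Bogachev \cite{Bg}. In simple groups of higher rank, Lee, Tiozzo and Van Limbeek \cite{LTV} and Kim and Zimmer \cite{KZ} proved singularity for discrete subgroups of infinite covolume. Their results do not cover lattices.

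Theorem \ref{A} will be derived from the following statement. Let $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ be the Lyapunov vector of $\mu$, and let $h(\mu)=\inf_n H(\mu^{*n})/n$ be the asymptotic entropy, where $H$ is Shannon entropy.

\begin{thm}[Strict entropy inequality]\label{B}
For every $\mu$ as above,
\[h(\mu)<\chi:=2(\lambda_1-\lambda_3).\]
\end{thm}

Our starting point is the work of Jaerisch, Kesseb\"ohmer and Stratmann \cite{JKS} on maximal cuspidal windings for Fuchsian groups. They obtain a limit law for an invariant measure from mixing, and then use asymptotic invariance to carry it over to every absolutely continuous measure. The cusp therefore imposes a condition which all such measures have to satisfy. We follow this scheme, but the statistic has to change. Unipotent elements of $\Gamma$ are exponentially distorted, so that the size of a single winding is no obstacle for a random walk.

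Instead, we view the walk as a path in a two-dimensional orbit of the diagonal group on $\Gamma\backslash G$, and we measure its flux through a transversal line. If $h(\mu)\ge\chi$, then a concentration estimate for Haar measure carries over to the walk and gives a conservation law: flux which is missing on one part of the line must reappear on another. We contradict this law with a long excursion into the cusp. Almost no flux crosses the excursion, and too little can pass around its ends.

Two further ideas are borrowed. The statistic behind the conservation law, a sum over a box of size $w^2\times w$, comes from the theory of directed polymers in dimension $1+1$; see Lacoin \cite{La}. The excursions are built by a variant of Cheung's construction of singular pairs \cite{Ch}. It is essential that they form a family of dimension greater than $1$, since this is the threshold in the exceptional set estimate of Lemma \ref{radon}, which is of the kind familiar from projection theorems \cite{Ma}.

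Section 2 contains the facts on random matrix products and mixing which we use, an estimate for Radon transforms, and the construction of the excursions. The two theorems are proved in Section 3.

\begin{rem}
The proof of the conservation law uses that $G$ has rank two. We make no assertion about $\SL_d(\Z)$ for $d\ge4$, or about the image of $\nu$ in the projective plane.
\end{rem}

\section{Preliminaries}

The letters $c,C$ denote positive constants which may depend on $\mu$ and may change from line to line.

\subsection{Random Matrix Products}
For $\xi\in\F$, let $v_\xi\in\R^3$ and $V_\xi\in\bigwedge^2\R^3$ be unit vectors representing its line and its plane. The Jacobian of $g\in G$ with respect to $m$ is $\operatorname{Jac}_g(\xi)=|gv_\xi|^{-2}|gV_\xi|^{-2}$. The symmetric Lipschitz function
\[\Delta(\eta,\xi):=|v_\xi\wedge V_\eta|\,|v_\eta\wedge V_\xi|\]
is positive precisely on transverse pairs. Let $(\gamma_n)_{n\in\Z}$ be independent with law $\mu$, and put $Z_n=\gamma_1\cdots\gamma_n$. Let $\check\mu$ be the law of $\gamma_1^{-1}$ and $\check\nu$ its Furstenberg measure. The following results are due to Furstenberg, Guivarc'h--Raugi, Goldsheid--Margulis, Le Page and Guivarc'h.

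\begin{prop}[see \cite{BL,BQ}]\label{rmp}
The following hold for $\mu$, and likewise for $\check\mu$.
\begin{enumerate}
\item We have $\lambda_1>\lambda_2>\lambda_3$. The means of $\log|\gamma v_\xi|$ and $\log|\gamma V_\xi|$ under $\mu\otimes\nu$ are $\lambda_1$ and $-\lambda_3$.
\item $\E\,d(Z_n\xi,Z_n\xi')\le Ce^{-cn}$ for all $\xi,\xi'\in\F$.
\item $\nu\{\xi:\Delta(\eta,\xi)\le\eps\}\le C\eps^c$ for all $\eta\in\F$ and $\eps>0$.
\end{enumerate}
\end{prop}

Call a measure on $\F$ \emph{$(B,k)$-regular} if every ball of radius $e^{-k}$ has mass at most $Be^{-3k}$.

\begin{lem}\label{ent}
Suppose that $h(\mu)\ge\chi$.
\begin{enumerate}
\item For each $\eps>0$ there is $L$ such that, for all $n\ge2$, we can write $\mu^{*n}$ as a sum $\mu'+\mu''$ of positive measures with $\mu'*m\le n^Lm$ and $\mu''(\Gamma)\le\eps$.
\item For each $k\ge1$, each of $\nu,\check\nu$ is the sum of a $(Ce^{k/1000},k)$-regular measure and a measure of mass at most $Ce^{-ck}$.
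\end{enumerate}
\end{lem}

\begin{proof}
Put $D(g)=\|g\|^2\|g^{-1}\|^2$. Both $D(g)$ and the density of $g_*m$ change by a bounded factor when $g$ is multiplied on the right by a bounded element. Since $\Gamma$ is discrete,
\begin{equation}\label{poinc}
\sum_{\gamma\in\operatorname{supp}\mu^{*n}}\frac{\gamma_*m}{D(\gamma)}\le C\int_{\|g\|\le e^{Cn}}\frac{g_*m}{D(g)}\,dg\le Cn^2m.
\end{equation}
For the last step, note that the integral is rotation invariant and that Haar measure has density at most $CD$ in Cartan coordinates.

Let $W=\log(\mu^{*n}(Z_n)D(Z_n))$. Parts (1) and (3) of Proposition \ref{rmp} give $\E\log D(Z_n)\le n\chi+C$. As $H(\mu^{*n})\ge n\chi$, we obtain $\E W\le C$. By \eqref{poinc}, $\E e^{-W}\le Cn^2$. Hence $\E W^-\le C\log n$, and so $\E W^+\le C\log n$. Restricting $\mu^{*n}$ to $\{W\le C\eps^{-1}\log n\}$ and using \eqref{poinc} proves (1). Since $D(g^{-1})=D(g)$, (1) also holds for $\check\mu$.

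For (2), expand $(\mu'+\mu'')^{*j}*m$ and note that $\mu''*m\le C^nm$. The terms with at most $2\eps j$ factors $\mu''$ add up to at most $(2n^LC^{2\eps n})^jm$. The other terms have total mass at most $e^{-2\eps^2j}$. Take $j=\lceil C_1k/n\rceil$, with $C_1$ large and depending only on $\mu$. By Proposition \ref{rmp}(2), $\nu$ and $\mu^{*nj}*m$ can be coupled at distance at most $e^{-k}$, except with probability $Ce^{-k}$. Now fix $\eps$ small and then $n$ large. The same argument applies to $\check\nu$.
\end{proof}

\subsection{The Space of Lattices}
Let $X=\Gamma\backslash G$, with Haar probability measure $dx$. The point $\Gamma g$ is the lattice $\Z^3g$ of row vectors, and its \emph{systole} is the length of a shortest non-zero vector. Let $\fa$ be the space of traceless diagonal matrices, and let $N,N^-$ be the upper and lower unipotent groups. Let $M$ be the group of diagonal sign matrices in $G$. The value of a function at an $M$-orbit means its average over that orbit. We put
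\[a_s=\operatorname{diag}(e^{s/3},e^{-2s/3},e^{s/3}),\qquad b_t=\exp(t\lambda),\qquad \Phi_s(x)=\Phi(xa_s).\]
Every element of $\exp\fa$ is uniquely of the form $b_ta_s$.

A matrix $g\in G$ with columns $g_1,g_2,g_3$ determines the transverse flags
\[\eta=(\langle g_3\rangle,\langle g_2,g_3\rangle),\qquad \xi=(\langle g_1\rangle,\langle g_1,g_2\rangle).\]
Those $g$ with given flags $\eta,\xi$ and with $|g_3|=|g_2\wedge g_3|=1$ form one coset $\fs(\eta,\xi)\in G/M$. Its elements lie in $\mathrm{SO}(3)N^-$, and modulo $M$ the orthogonal factor depends only on $\eta$. For these elements $\Delta^{-1}=|g_1||g_1\wedge g_2|$, and reading off the entries of the unipotent factor gives
\begin{equation}\label{norm}
\|\fs(\eta,\xi)^{\pm1}\|\le C/\Delta(\eta,\xi).
\end{equation}
In the coordinates $\fs(\eta,\xi)e^\tau$ on $G/M$, with $\tau\in\fa$, Haar measure is a multiple of $\Delta^{-2}\,dm(\eta)\,dm(\xi)\,d\tau$. From now on $\rho$ is a fixed large constant.

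\begin{lem}\label{dens}
For $0<\eps\le1$, the image in $X$ of $1_{\{\Delta\le\eps,\,|\tau|\le\rho\}}\,dm\,dm\,d\tau$ has density at most $C\eps^c$.
\end{lem}

\begin{proof}
The density at $\Gamma g$ is a multiple of $\sum_\gamma W(\gamma g)$, where $W=\Delta^21_{\{\Delta\le\eps,|\tau|\le\rho\}}$. Left multiplication by a bounded element changes $\log\Delta$ and $\tau$ by bounded amounts. If $O$ is a small neighbourhood of the identity, the sets $O\gamma g$ are disjoint, whatever $g$ is. The sum is therefore at most $C(m\otimes m)\{\Delta\le C\eps\}\le C\eps^c$.
\end{proof}

Derivatives on $X$ are taken along left invariant vector fields, and $\|\cdot\|_{C^p}$ is the corresponding supremum norm.

\begin{prop}[\cite{KM,BEG}]\label{mix}
\leavevmode
\begin{enumerate}
\item There is $p\ge2$ such that for all smooth $\Phi,\Psi$ and all $s\in\R$,
\[\Big|\int\Psi\Phi_s-\int\Psi\int\Phi\Big|\le Ce^{-c|s|}\|\Psi\|_{C^p}\|\Phi\|_{C^p}.\]
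\item Let $\Phi\in C_c^\infty(X)$ and $\Phi^\circ=\Phi-\int\Phi$. If one of $\tau_1,\dots,\tau_j\in\fa$ is at distance at least $L$ from all the others, then $|\int\prod_i\Phi^\circ(xe^{\tau_i})\,dx|\le Ce^{-cL}$, with $c,C$ depending on $j$ and $\Phi$.
\end{enumerate}
\end{prop}

In \cite{BEG}, exponential mixing of all orders is stated for pairwise distant elements, with a product of Sobolev norms in the error term. To deduce (2), fix a small $\theta>0$ and choose $i\le j^2$ such that no mutual distance lies in $[\theta^{i+1}L,\theta^iL)$. Group the factors into clusters of diameter less than $\theta^{i+1}L$. One cluster is a single factor of mean zero, so the integral is at most $C\exp(C\theta^{i+1}L-c\theta^iL)$.

\subsection{Radon Transforms}

\begin{lem}\label{radon}
Let $0<r\le1$, and let $f$ be a smooth function supported in a fixed cube of $\R^3$, with $|f|\le1$, $|\nabla f|\le1/r$ and $\|f\|_{H^{-1}}\le r$. For $(\alpha,\beta)$ in a fixed bounded set, put
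\[f^*(\alpha,\beta)=\sup_{x_0,z_0}\Big|\int_{x<x_0}\int_{z<z_0}f(x,\alpha x+\beta,z)\,dz\,dx\Big|.\]
Then $f^*\le C$, and $f^*\le Cr^{1/100}$ outside a union of $Cr^{-107/100}$ discs of radius $r$.
\end{lem}

\begin{proof}
Let $\theta=1/100$. At the cost of an error $Cr^\theta$, the indicators of the quadrants can be replaced by $Cr^{-2\theta}$ smooth functions $\varphi(x,z)$ with $|\varphi|\le1$ and $|\nabla\varphi|\le Cr^{-\theta}$. For each of them, $g(x,y)=\int f(x,y,z)\varphi(x,z)\,dz$ satisfies
\[\|g\|_{H^{-1/2}}^2\le\|g\|_{H^{-1}}\|g\|_2\le Cr^{1-\theta}.\]
Put $\mathcal Rg(\alpha,\beta)=\int g(x,\alpha x+\beta)\,dx$. By the Fourier slice theorem, the $L^2$-norm of $\mathcal Rg$ on a bounded set is at most $C\|g\|_{H^{-1/2}}$; see \cite[Section II.5]{Na}. Also, $\mathcal Rg$ is $C/r$-Lipschitz. Each point with $|\mathcal Rg|>r^\theta$ is thus the centre of a disc of radius $cr^{1+\theta}$ which contributes $cr^{2+4\theta}$ to $\int|\mathcal Rg|^2$. So an $r$-separated set of such points has at most $Cr^{-1-5\theta}$ elements. Summing over $\varphi$ gives the claim.
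\end{proof}

Let $Q^+$ be the stabiliser of the plane $\langle e_1,e_3\rangle$, and put $u_y=u_y^+=I+y_1E_{21}+y_2E_{23}$ for $y\in\R^2$. Let $Q^-$ and $u_y^-$ be the transposes. Then $a_{-s}u_y^\pm a_s=u^\pm_{e^{\pm s}y}$.

We call a smooth function $\Psi$ on $X$ \emph{$(A,\pm)$-tame} if there is a function $\Theta$ which bounds, pointwise, the absolute values of $\Psi$ and of its derivatives of order at most two along $Q^\pm$, and which satisfies
\begin{equation}\label{tame}
\frac1{4r^2}\int_{[-r,r]^2}\Theta(xu_y^\pm)\,dy\le Ar^{-9/10}\qquad(x\in X,\ 0<r\le1).
\end{equation}
In this case $\int\Theta\le A$. Moreover, $\Psi_s$ is $(4A,\pm)$-tame for $\pm s\ge0$, since derivatives along $Q^\pm$ do not grow and a larger square can be covered by smaller ones.

Let $S_k$ be the Markov operator on $\F$ whose kernel is a multiple of $\varrho(e^kd(\xi,\xi'))$, for a fixed smooth bump $\varrho\ge0$ of small support which is constant near $0$. Fix a smooth $\psi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

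\begin{lem}\label{step}
There is $\delta\in(0,1)$ with the following property. Let the measures $\varpi^\tau$, $|\tau|\le\rho$, and $\varpi$ be $(B,k)$-regular, and let $\Psi$ be $(A,+)$-tame or $(A,-)$-tame. Put
\[I_i=\iiint_{|\tau|\le\rho}\psi(e^{\delta k}\Delta)\,\Psi(\Gamma\fs(\eta,\xi)e^\tau)\,S_i\varpi^\tau(\eta)\,S_i\varpi(\xi)\,dm\,dm\,d\tau.\]
Then $|I_{k+1}-I_k|\le CAB^2e^{-k/200}$.
\end{lem}

\begin{proof}
We treat the sign $+$. For the other sign, exchange the projective plane with its dual. Constants in exponents below do not depend on $\delta$.

Put $r=e^{-k}$ and $f=(S_{k+1}-S_k)\varpi$. The smoothed densities are at most $CB$, and $|\nabla f|\le CB/r$. Poincar\'e's inequality on balls of radius $r$ gives $|\int f\varphi\,dm|\le CBr\|\nabla\varphi\|_1$. Hence Lemma \ref{radon} applies to $f/(CB)$ in any chart, after a smooth cut-off. The difference $I_{k+1}-I_k$ is a sum of two integrals, in each of which one factor is such a difference. We estimate the one containing $f(\xi)$. The other is handled in the same way, with $\eta$ and $\xi$ exchanged.

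View $\eta,\xi$ as pointed projective lines, and let $\Pi=\langle g_1,g_3\rangle$ be the line joining their points. We use a fixed partition of unity on the compact manifold of triples $(\eta,\xi,\Pi)$ for which both points lie on $\Pi$. We may then work in an affine chart, with bounded coordinates, in which
\[\Pi=\{y=\alpha x+\beta\},\qquad \xi=(x,\alpha x+\beta,z),\qquad\eta=(x',\alpha x'+\beta,z').\]
Here $z,z'$ are slopes. In these coordinates $m\otimes m$ has density $|x-x'|$ times a positive smooth function. On the support of the integrand, $|x-x'|\ge c\Delta\ge ce^{-\delta k}$.

When only $x$ and $z$ vary, $\fs(\eta,\xi)e^\tau$ stays in one coset of $Q^+$, and its derivatives of order at most two are bounded by $Ce^{C\delta k}$. We integrate by parts in $x$ and in $z$. This bounds the integral by
\[CBe^{C\delta k}\iiint_{\Delta\ge e^{-\delta k},\ |\tau|\le\rho}f^*(\Pi)\,\Theta(\Gamma\fs(\eta,\xi)e^\tau)\,dm\,dm\,d\tau.\]
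By Lemmas \ref{dens} and \ref{radon}, this is at most
\[CB^2e^{C\delta k}\Big(Ar^{1/100}+\int_Y\Theta\Big),\]
where $Y$ consists of the points $\Gamma g$ with $\|g\|\le Ce^{\delta k}$ and with $\langle g_1,g_3\rangle$ in one of the exceptional discs.

Multiplication on the right by $u_y$, $y\in[-r,r]^2$, moves this plane by at most $Ce^{C\delta k}r$. By rotation invariance of Haar measure, the union of the sets $Yu_y$ therefore has measure at most $Ce^{C\delta k}r^{93/100}$. Averaging over $y$ and using \eqref{tame}, we get $\int_Y\Theta\le CAe^{C\delta k}r^{3/100}$. It remains to choose $\delta$ small.
\end{proof}

\subsection{Long Cuspidal Excursions}
Let $R$ be large, let $n_*\ge2$ be an integer, and put
\[T=\tfrac92\log R,\qquad \ell=(n_*-1)T.\]
Constants in this subsection depend on neither $R$ nor $n_*$. For an interval $I$, let
\[\mathcal B_I^L=\{g\in G:\|a_{-s}ga_s\|\le L\text{ for all }s\in I\}.\]

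\begin{lem}\label{tree}
There is a non-empty finite set $\mathcal G\subset G$ with the following properties.
\begin{enumerate}
\item For $g_0\in\mathcal G$ and $s\in[0,\ell]$, the systole of $\Gamma g_0a_s$ is at most $CR^{-1/3}$.
\item For every $L\ge1$, every $g\in G$ and every interval $I\subset[0,\ell]$,
\[\frac1{\#\mathcal G}\sum_{g_0\in\mathcal G}\#\{\gamma\in\Gamma:g_0^{-1}\gamma g\in\mathcal B_I^L\}\le C_LR^Ce^{-11|I|/10}.\]
\end{enumerate}
\end{lem}

\begin{proof}
We construct a tree of rational points $y=p/q\in\mathbb Q^2$, with $(p,q)\in\Z^3$ primitive and with root $0$. The lattice $\Lambda_y=\Z^2+\Z y$ has covolume $1/q$. In generation $n$ we require that
\begin{equation}\label{gen}
R^{3n}\le q\le2R^{3n},\qquad |z|\ge\tfrac12R^{-1/2}R^{-3n/2}\quad(0\ne z\in\Lambda_y).
\end{equation}

Given such a point $y$, choose a primitive $z\in\Lambda_y$ with $R\le R^{3n/2}|z|\le2R$. There are at least $cR^2$ choices, because by \eqref{gen} the error in the lattice point count, after M\"obius inversion, is $O(R^{3/2}\log R)$. Next choose $(p',q')\in\Z^3$ with $p'-q'y=z$ and $R^{3n+3}\le q'\le2R^{3n+3}$. The admissible $q'$ form a progression modulo $q$, so there are at least $cR^3$ choices. Put $y'=p'/q'$.

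As $z$ is primitive, $(p,q)$ and $(p',q')$ belong to a basis of $\Z^3$. Hence $p-qy'=-qz/q'$ is primitive in $\Lambda_{y'}$. Its length lies between $\frac12$ and $4$ times $R^{-1/2}R^{-3(n+1)/2}$. Its squared length is thus less than the covolume, so it is the only shortest vector up to sign. This proves \eqref{gen} for $y'$. Since $0<q<q'/2$, it also shows that $y'$ determines $y$.

We keep exactly $b=\lceil e^{11T/10}\rceil\le cR^5$ children of each vertex. Since $y'-y=z/q'$, every descendant $\hat y$ of $y$ satisfies
\begin{equation}\label{desc}
|\hat y-y|\le3R^{-2}e^{-nT}.
\end{equation}
Let $\mathcal G$ consist of the matrices $u_{\hat y}a_T$ with $\hat y$ in generation $n_*$.

By \eqref{desc}, the vector $(-p_1,q,-p_2)u_{\hat y}a_{nT+\sigma}$ has length at most $C(R^{-2}e^{\sigma/3}+e^{-2\sigma/3})$. This is at most $CR^{-1/3}$ for $\frac12\log R\le\sigma\le5\log R$. The latter interval has length $T$, and (1) follows.

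For (2), observe that by \eqref{gen} the lattice $\Z^3u_ya_{nT}$ has systole at least $\frac12R^{-1/2}$. We draw two conclusions. First, distinct points of generation $n$ within $Ce^{-nT}$ of $y$ give distinct bounded vectors in this lattice. So there are at most $CR^{3/2}$ such points. Second, the lattice has a basis of length $R^{O(1)}$, and hence it has only $R^{O(1)}$ automorphisms of norm $R^{O(1)}$.

Write $I+T=[\sigma,\sigma']$, $n=\lfloor\sigma/T\rfloor$ and $n'=\lfloor\sigma'/T\rfloor$. After replacing $g$ by $ga_{-T}$, the condition in (2) reads $u_{\hat y}^{-1}\gamma g\in\mathcal B^L_{[\sigma,\sigma']}$. Fix the ancestor $y$ of $\hat y$ in generation $n$. The condition implies that $(u_ya_{nT})^{-1}\gamma ga_\sigma$ has norm at most $C_LR^C$. By the second conclusion, this leaves at most $C_LR^C$ possibilities for $\gamma$. For each of them, the admissible $\hat y$ lie in a disc of radius $C_Le^{-\sigma'}$. By the first conclusion and \eqref{desc}, they make up a proportion at most $C_LR^{3/2}b^{-(n'-n)}$ of the last generation of descendants of $y$. As $n'-n\ge|I|/T-1$, this proves (2).
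\end{proof}

\begin{prop}\label{wall}
There is $\Phi\in C_c^\infty(X)$ with $\Phi\ge0$ and $\int\Phi=1$ such that:
\begin{enumerate}
\item $\Phi$ is $(R^C,+)$-tame and $\Phi_{-\ell}$ is $(R^C,-)$-tame;
\item for $s\in[-\ell,0]$, we have $\|\Phi_s\|_{C^2}\le e^{C\ell}$, and $\Phi_s$ is supported on lattices of systole at most $CR^{-1/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $0\le\varphi\in C_c^\infty(G)$ equal to $1$ near the identity. Put $\tilde\varphi(g)=c_\ell\varphi(g)\varphi(a_{-\ell}ga_\ell)$, where $c_\ell\le Ce^{2\ell}$ is chosen so that the integral is $1$. The support of $\tilde\varphi$ lies in $\mathcal B^L_{[0,\ell]}$ for a fixed $L$. Define
\[\Phi(\Gamma g)=\frac1{\#\mathcal G}\sum_{g_0\in\mathcal G}\sum_{\gamma\in\Gamma}\tilde\varphi(g_0^{-1}\gamma g).\]
Define $\Theta$ in the same way from $Ce^{2\ell}$ times the indicator of $\mathcal B^L_{[0,\ell]}$. Then $\Theta$ bounds $\Phi$ and its first two derivatives along $Q^+$. Lemma \ref{tree}(2) gives $\Theta\le R^Ce^{9\ell/10}$. This yields \eqref{tame} for $r\le e^{-\ell}$. Together with Lemma \ref{tree}(1), it also yields (2), since each derivative costs at most $Ce^{2\ell}$.

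Let $r=e^{-k}$ with $0\le k\le\ell$. For any $g$, the set of $y\in[-r,r]^2$ with $gu_y\in\mathcal B^L_{[0,\ell]}$ has diameter at most $Ce^{-\ell}$. It is empty unless $g\in\mathcal B^{CL}_{[0,k]}$. By Lemma \ref{tree}(2), the left side of \eqref{tame} is therefore at most $R^Cr^{-2}r^{11/10}$, as required.

Finally, $\Phi_{-\ell}$ is given by the same formula, with $\mathcal Ga_\ell$ in place of $\mathcal G$ and $-\ell$ in place of $\ell$. So the same argument applies to it, with $u_y^-$ and the interval $[\ell-k,\ell]$.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $h(\mu)\ge\chi$. We begin by defining the flux of the walk.

The limit flags of the past and of the future form a stationary sequence $(\eta_n,\xi_n)$, with
\[\eta_n=\gamma_n^{-1}\eta_{n-1},\qquad \xi_n=\gamma_n^{-1}\xi_{n-1}.\]
Here $\eta_n$ has law $\check\nu$ and is measurable with respect to $\mathcal P_n=\sigma(\gamma_i:i\le n)$, while $\xi_n$ has law $\nu$ and is independent of $\mathcal P_n$. Put $x_n=\Gamma\fs(\eta_n,\xi_n)$. Then $x_n=x_{n-1}\exp\tau(\gamma_n,\eta_{n-1})$, where the first and last entries of $\tau(\gamma,\eta)\in\fa$ are $\log|\gamma^{-1}V_\eta|$ and $-\log|\gamma^{-1}v_\eta|$. These increments are bounded and have mean $\lambda$. Summing them, we write
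\[x_n=x_0b_{t_n}a_{s_n}\qquad(n\in\Z),\]
where $t_n/n\to1$ almost surely as $n\to\pm\infty$. By Proposition \ref{rmp}(2) for $\check\mu$, the series $\sum_n\E(s_n-s_{n-1}\mid\eta_0)$ over $n\ge1$ converges uniformly. Hence $(s_n)_{n\ge0}$ differs by a bounded amount from a martingale with bounded increments, and Doob's inequality gives
\begin{equation}\label{doob}
\E\max_{0\le i\le n}s_i^2\le Cn.
\end{equation}

Let $t_n^*=\max_{i\le n}t_i$ and $l_n=t_n^*-t_{n-1}^*$. The sequence $(l_n)$ is stationary, bounded, non-negative and adapted to $(\mathcal P_n)$, and it has mean $1$. Fix a smooth, compactly supported probability density $\vartheta$ on $\fa$. For a $\mathcal P_0$-measurable variable $0\le V\le1$, define a measure on $X$ by
\[J^V(\Phi)=\E\Big(V\int_{-l_0}^0\int_\fa\Phi(x_0b_te^\tau)\vartheta(\tau)\,d\tau\,dt\Big).\]
The \emph{flux} is the probability measure $J=J^1$. Since past and future are independent,
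\[J^V(\Phi)=\iiint\Phi(\Gamma\fs(\eta,\xi)e^\tau)\,d\omega^\tau(\eta)\,d\nu(\xi)\,d\tau,\]
where $\omega^\tau(Y)=\E\big(V1_Y(\eta_0)\int_{-l_0}^0\vartheta(\tau-t\lambda)\,dt\big)$. Let $\omega$ be the probability measure $\omega(Y)=\E(l_01_Y(\eta_0))$. Then $\omega\le C\check\nu$, and $\omega^\tau$ and its $\tau$-derivatives are dominated by multiples of $\omega$. Because $l_0$ is bounded, we may assume that $\omega^\tau=0$ for $|\tau|>\rho$.

With $\delta$ from Lemma \ref{step}, define $j_k\in C_c^\infty(X)$ by
\[\int j_k\Phi=\iiint\psi(e^{\delta k}\Delta)\,\Phi(\Gamma\fs(\eta,\xi)e^\tau)\,S_k\omega^\tau(\eta)\,S_k\nu(\xi)\,dm\,dm\,d\tau.\]
Then $j_k\,dx\to J^V$ weakly. By \eqref{norm} and Lemma \ref{dens}, $\|j_k\|_{C^p}\le Ce^{Ck}$. The contradiction will follow from four claims.

\begin{description}
\item[Claim 1] Uniformly in $V$, we have $|J^V(\Phi_s)-J^V(1)\int\Phi|\le Ce^{-c|s|}\|\Phi\|_{C^p}$.
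\item[Claim 2] For every $\Phi\in C_c^\infty(X)$, we have $\int_\R\big(J(\Phi_s)-\int\Phi\big)\,ds=0$.
\item[Claim 3] For all $k\ge1$, the measures $\nu$ and $\omega$ are $(Ck,k)$-regular.
\item[Claim 4] Let $\Phi\in C_c^\infty(X)$ be an $(A,\pm)$-tame probability density, with $A\ge3$. Then $\int_{\pm s>0}|J(\Phi_s)-1|\,ds\le C(\log A)^3$.
\end{description}

\noindent\textit{Claim 1.}
Suppose that $\Psi$ and its first two derivatives along $Q^+$, or along $Q^-$, are bounded by a constant $A$. Then $\Psi$ is tame with $\Theta=A$. We compare $\int j_{k+1}\Psi$ with $\int j_k\Psi$. Changing the cut-off $\psi$ costs at most $CAe^{-ck}$, by Proposition \ref{rmp}(3). Split $\nu$ and $\check\nu$ as in Lemma \ref{ent}(2), and split $\omega^\tau\le C\check\nu$ accordingly. The parts of small mass cost $CAe^{-ck}$. By Lemma \ref{step}, the regular parts cost $CAe^{k/500-k/200}$. Summing over the scales, we obtain
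\begin{equation}\label{approx}
\Big|J^V(\Psi)-\int j_k\Psi\Big|\le CAe^{-ck}.
\end{equation}
For every $s$, this applies to $\Psi=\Phi_s-\int\Phi$ with $A=C\|\Phi\|_{C^2}$. By Proposition \ref{mix}(1), $|\int j_k\Psi|\le Ce^{Ck-c|s|}\|\Phi\|_{C^p}$. Take $k$ to be a small multiple of $|s|$.

\medskip
\noindent\textit{Claim 2.}
Here constants may depend on $\Phi$, which we may assume to be $M$-invariant. Put $\Psi(x)=\int\Phi(xe^\tau)\vartheta(\tau)\,d\tau-\int\Phi$. For large $w$, consider the maximum
\[\mathcal M_w(x)=\sup_{w^{3/2}/2\le t'\le t''\le w^2}\Big|\int_{t'}^{t''}\!\!\int_{-w}^w\Psi(xb_ta_s)\,ds\,dt\Big|.\]

We first estimate $\mathcal M_w$ for Haar measure. Expand the $2j$-th moment of one of these integrals. By Proposition \ref{mix}(2), the tuples in which some point is at distance at least $\log^2w$ from the others contribute $O_j(1)$. The remaining tuples form at most $j$ clusters, so they have volume $O_j((w^3\log^8w)^j)$. Rounding $t',t''$ to integers costs $O(w)$. Markov's inequality and a union bound now give, for all $\eps>0$ and all $L$,
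\begin{equation}\label{haar}
\operatorname{vol}\{\mathcal M_w>\eps w^2\}=O_{\eps,L}(w^{-L}).
\end{equation}

Next we carry this over to the walk, and show that
\begin{equation}\label{transfer}
\mathcal M_w(x_0)/w^2\to0\quad\text{in probability}.
\end{equation}
Fix $\eps>0$. The function $\mathcal M_w$ is $e^{Cw^2}$-Lipschitz. Let $n=\lceil C_1w^2\rceil$ with $C_1$ large. By Proposition \ref{rmp}(2) and (3), we may replace $\xi_0$ by a flag $\xi$ of law $\mu^{*n}*m$ which is independent of $\eta_0$. Let $g$ be independent and uniformly distributed in the $\eps$-ball of $\exp(\fa)N$. Then
\[|\mathcal M_w(xg)-\mathcal M_w(x)|\le C\eps w^2\]
for all $x$. Indeed, $N$ is contracted by a factor $\exp(-cw^{3/2})$ throughout the box, and the diagonal part shifts the box by $O(\eps)$.

Discard the event $\Delta(\eta_0,\xi)<\eps$ and the part $\mu''$ from Lemma \ref{ent}(1). Together they have probability $O(\eps^c)$. On the remaining event, the $N^-$-component of $\fs(\eta_0,\xi)$ lies in a compact set and, given $\eta_0$, has density at most $C_\eps n^L$. The product map from $N^-\times\exp(\fa)N$ is a diffeomorphism onto an open subset of $G$. So on this event $\Gamma\fs(\eta_0,\xi)g$ has density at most $C_\eps n^L$ in $X$. Now \eqref{haar} implies \eqref{transfer}.

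We pass from \eqref{transfer} to expectations by a stopping argument. Put $n_0=\lceil w^{3/2}\rceil$ and $n_1=\lfloor c_1w^2\rfloor$. By \eqref{doob}, we can fix $0<c_1<1/2$ such that $\max_{0\le n\le n_1}|s_n|\le w/2$ with probability at least $3/4$. For $n_0\le n\le n_1$, let
\[\Sigma_n=\int_{t^*_{n_0}}^{t_n^*}\int_{-w}^w\Psi(x_0b_ta_s)\,ds\,dt.\]
We always have $|\Sigma_n|\le Cw^3$. By \eqref{transfer}, $\max_n|\Sigma_n|/w^2\to0$ in probability.

As $\Sigma_n$ depends on the future, we need an adapted substitute for it. Adjoin to all $\mathcal P_n$ an independent flag $\zeta$ of law $\nu$. Define $\Sigma_n'$ like $\Sigma_n$, but with $x_0$ replaced by $\Gamma\fs(\eta_n,\zeta)b_{-t_n}a_{-s_n}$. Then $\Sigma_n'$ is $\mathcal P_n$-measurable. Modulo $M$, we have $\fs(\eta_n,\zeta)=\fs(\eta_n,\xi_n)g_n$ with $g_n\in N^-$. By \eqref{norm} and Proposition \ref{rmp}(3), the event
\[\Omega=\{\|g_n\|\le e^{w/2}\text{ for all }n_0\le n\le n_1\}\]
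has probability $1-O(e^{-cw})$. Suppose that $|s|,|s_n|\le w$ and $t\le t_n-Cw$. Moving $g_n$ past $b_{t-t_n}a_{s-s_n}$ then contracts its off-diagonal entries by at least $e^{-w}$. Also, $l_n>0$ implies $t_n=t_n^*$. Hence there is $C_0$ such that, on $\Omega$,
\begin{equation}\label{proxy}
|\Sigma_n-\Sigma_n'|\le C_0w^2\quad\text{whenever }l_n>0\text{ and }|s_n|\le w.
\end{equation}

Let $\kappa$ be the first $n\ge n_0$ at which one of the following occurs:
\[n=n_1;\qquad |s_n|>w/2;\qquad l_n>0\ \text{ and }\ |\Sigma_n'|>(C_0+1)w^2.\]
The sequence $\Sigma_n$ changes only when $l_n>0$, and then by $O(w)$. So \eqref{proxy} gives $|\Sigma_\kappa|\le Cw^2$ on $\Omega$. It also shows that the third rule causes the stop with probability $o(1)$. Consequently, for large $w$,
\begin{equation}\label{stop}
\E\Sigma_\kappa=o(w^2),\qquad \E(\kappa-n_0)\ge c_1w^2/2.
\end{equation}

On the other hand,
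\[\Sigma_\kappa=\sum_{n_0<n\le n_1}1_{\{\kappa\ge n\}}\int_{-l_n}^0\int_{-w-s_n}^{w-s_n}\Psi(x_nb_ta_s)\,ds\,dt.\]
Fix $u>0$. For large $w$ and $n_0<n\le\kappa$, the inner interval contains $[-u,u]$. For each $s$, the weight $1_{\{\kappa\ge n,\ |s+s_n|\le w\}}$ is $\mathcal P_n$-measurable. We apply Claim 1 at time $n$, conditionally on $\zeta$. It shows that the range $|s|>u$ contributes $O(e^{-cu}w^2)$ to $\E\Sigma_\kappa$. The integrals over $|s|\le u$ form a bounded, stationary, ergodic sequence with mean
\[m_u=\int_{-u}^u\Big(J(\Phi_s)-\int\Phi\Big)\,ds.\]
By the ergodic theorem, their centred partial sums up to time $n_1$ are uniformly $o(w^2)$, almost surely and in mean. Therefore
\[\E\Sigma_\kappa=m_u\E(\kappa-n_0)+O(e^{-cu}w^2)+o(w^2).\]
By \eqref{stop}, $|m_u|\le Ce^{-cu}$. Letting $u\to\infty$ proves the claim.

\medskip
\noindent\textit{Claim 3.}
By Proposition \ref{rmp}(3), there is $\eps_0>0$ such that every set $\{\Delta(\zeta,\cdot)\ge\eps_0\}$ has mass at least $1/2$ for both $\nu$ and $\omega$. Let $k$ be large, and let $Y,Y'$ be balls of radius $e^{-k}$ such that $\Delta\ge\eps_0$ somewhere on $Y\times Y'$. By periodising a bump function on $G$, we obtain $\Phi\ge0$ with
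\[\int\Phi\le Ce^{-6k},\qquad\|\Phi\|_{C^p}\le e^{Ck},\qquad J(\Phi_s)\ge\omega(Y)\nu(Y')\quad(0\le s\le1).\]
Since $J$ is positive, Claims 1 and 2 give, for all $u\ge1$,
\[\omega(Y)\nu(Y')\le\int_{-u}^uJ(\Phi_s)\,ds\le Cue^{-6k}+Ce^{Ck-cu}.\]
Taking $u$ to be a large multiple of $k$, we get $\omega(Y)\nu(Y')\le Cke^{-6k}$. Now fix one of the two balls, with centre $\zeta$. Sum over a cover of $\{\Delta(\zeta,\cdot)\ge\eps_0\}$ by $Ce^{3k}$ choices of the other. This proves the claim.

\medskip
\noindent\textit{Claim 4.}
From now on $V=1$. By Claim 3, Lemma \ref{dens} and \eqref{norm},
\begin{equation}\label{sup}
j_k\le Ck^2\ \text{ on }X,\qquad j_k(x)\le Ck^2\eps^c\ \text{ if }x\text{ has systole at most }\eps.
\end{equation}
We treat the sign $+$, the other being symmetric. Let $s\ge0$, so that $\Phi_s$ is $(4A,+)$-tame. Lemma \ref{step} now applies with $B=Ck$, and no part of the measures has to be discarded. By Lemma \ref{dens}, changing the cut-off costs at most $Ck^2e^{-ck}$. Summing over the scales gives
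\begin{equation}\label{approx2}
\Big|J(\Phi_s)-\int j_k\Phi_s\Big|\le CAe^{-ck}.
\end{equation}
With $k=\lceil C\log A\rceil$, it follows from \eqref{sup} that $J(\Phi_s)\le C(\log A)^2$.

To treat large $s$, let $\Phi^\eps$ be the average of the functions $\Phi(\cdot\,g)$ against a smooth bump of radius $\eps$ in $G$. By \eqref{tame} with $r=1$, we have $\|\Phi^\eps\|_{C^p}\le CA\eps^{-C}$. Each such $g$ is a product $u_yq$, with $|y|\le C\eps$ and with $q\in Q^+$ within $C\eps$ of the identity. Moreover, $\|\Phi(\cdot\,q)-\Phi\|_1\le C\eps A$ and $a_su_y=u_{e^{-s}y}a_s$. Hence
\[\Big|\int j_k\Phi_s-\int j_k(\Phi^\eps)_s\Big|\le C\eps A\|j_k\|_{C^1}.\]
By \eqref{approx}, $\int j_k=1+O(e^{-ck})$. Together with \eqref{approx2} and Proposition \ref{mix}(1), this gives
\[|J(\Phi_s)-1|\le CA\big(e^{-ck}+\eps e^{Ck}+\eps^{-C}e^{Ck-cs}\big).\]
Take $\eps=e^{-(C+1)k}$, with $k$ a small multiple of $s$. Then $|J(\Phi_s)-1|\le CAe^{-cs}$. Using the first bound for $s\le C\log A$ and the second for larger $s$, we obtain the claim.

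\medskip
To finish, let $\Phi$ be the function from Proposition \ref{wall}, with $n_*=\lceil(\log R)^3\rceil$. Then $\ell$ is comparable to $(\log R)^4$. For $s\in[-\ell,0]$, we apply \eqref{approx} and \eqref{sup} with $k$ a large multiple of $\ell$, and find that
\[J(\Phi_s)\le C\ell^2R^{-c}+Ce^{-\ell}\le\tfrac12\]
for large $R$. Claim 4 applies to $\Phi$ with the sign $+$, and to $\Phi_{-\ell}$ with the sign $-$. By Claim 2,
\[0=\int_\R(J(\Phi_s)-1)\,ds\le-\frac\ell2+C(\log R)^3.\]
The right side is negative for large $R$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{B}, $\eps=(\chi-h(\mu))/3$ is positive. Let $Y_n$ be the set of flags $\gamma\xi$ for which
\[\mu^{*n}(\gamma)\ge e^{-n(h(\mu)+\eps)}\qquad\text{and}\qquad\operatorname{Jac}_\gamma(\xi)\le e^{-n(\chi-\eps)}.\]
By the Shannon theorem \cite{KV}, $-n^{-1}\log\mu^{*n}(Z_n)\to h(\mu)$ almost surely. By the ergodic theorem and Proposition \ref{rmp}(1), $n^{-1}\log\operatorname{Jac}_{Z_n}(\xi_n)\to-\chi$ almost surely. Since $\xi_0=Z_n\xi_n$, the set $\liminf Y_n$ has full $\nu$-measure.

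At most $e^{n(h(\mu)+\eps)}$ elements $\gamma$ occur in the definition of $Y_n$. For each of them, the maps $\gamma^{-1}$ and $\log\operatorname{Jac}_\gamma$ are $e^{Cn}$-Lipschitz. Put $r_n=e^{-C_1n}$ with $C_1$ large. The $r_n$-neighbourhood of $Y_n$ then has $m$-measure at most $Ce^{-\eps n}$. So $Y_n$ is covered by $Cr_n^{-3+\eps/C_1}$ balls of radius $r_n$. It follows that $\liminf Y_n$ has Hausdorff dimension at most $3-\eps/C_1$.
\end{proof}

\end{document}
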